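\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{carleson}{Carleson's theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Cbar}{\overline{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\BMOA}{\mathrm{BMOA}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\cut}{\operatorname{cut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

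\title{The corona theorem and analytically homogeneous domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Omega$ be a plane domain whose Carath\'eodory metric is comparable to its quasihyperbolic metric. We prove the corona theorem for $\Omega$, with polynomial bounds and with no further assumption. Thus Carleson's theorem on homogeneous subsets of the line extends to arbitrary closed sets in the plane once length is replaced by analytic capacity. The result applies to every domain whose universal covering $F$ satisfies $\log F'\in\BMOA(\D)$, and to the complements of all self-similar square Cantor sets of dimension greater than one. It is deduced from a version of Carleson's contour theorem in $\Omega$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subsetneq\C$ be a domain. We write $E=\Cbar\setminus\Omega$ and $d(z)=\dist(z,E)$. The Carath\'eodory density of $\Omega$ is
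\[
c_\Omega(z)=\sup\{|h'(z)|:h\in H^\infty(\Omega),\ \|h\|_\infty\le1,\ h(z)=0\},
\]
and it never exceeds $1/d(z)$. We call $\Omega$ \emph{analytically homogeneous} if, for some $\gamma_0>0$,
\begin{equation}\label{eq:H}
c_\Omega(z)\,d(z)\ge\gamma_0\qquad(z\in\Omega).
\end{equation}
The name comes from the following condition on a compact set $K$, in which $\gamma$ is analytic capacity:
\begin{equation}\label{eq:density}
\gamma\bigl(K\cap\overline D(x,r)\bigr)\ge cr\qquad(x\in K,\ 0<r\le\diam K).
\end{equation}
It implies \eqref{eq:H} for the complement of $K$, after a point of $K$ is sent to $\infty$ (Section~\ref{sec:ex}). On the real line $\gamma$ is one quarter of Lebesgue measure \cite{Po60}, so for $K\subset\R$ condition \eqref{eq:density} is Carleson-homogeneity. This notion was introduced in order to prove the following result.

\begin{carleson}[\cite{Ca83}]
If $K\subset\R$ is a Carleson-homogeneous compact set, then the corona theorem holds in $\Cbar\setminus K$.
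\end{carleson}

Jones and Marshall \cite{JM} gave another proof, which applies when the critical points of Green's function form an interpolating sequence. Jones (unpublished) and NewDelman \cite{ND} treated homogeneous subsets of Lipschitz graphs. Handy \cite{Ha}, who pointed out the analogy between \eqref{eq:density} and Carleson's condition, treated square Cantor sets whose $n$th relative gap is $o(1/\log\log n)$. For gaps of fixed relative size the critical points are not interpolating, by an example of Jones described in \cite{Ha}. Recently Matsuzaki and Tao \cite{MT} showed that a Denjoy domain is Carleson-homogeneous exactly when its universal covering $F$ satisfies $\log F'\in\BMOA(\D)$. Both this condition and \eqref{eq:density} make sense for every plane domain, and we show that each of them suffices for the corona theorem.

\begin{theorem}\label{thm:corona}
Let $\Omega$ satisfy \eqref{eq:H}. If $f_1,\dots,f_n\in H^\infty(\Omega)$ and $0<\delta\le\max_j|f_j|\le1$ in $\Omega$, then there are $g_1,\dots,g_n\in H^\infty(\Omega)$ such that
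\[
f_1g_1+\dots+f_ng_n=1,\qquad \|g_j\|_\infty\le(C/\delta)^{Nn},
\]
where $C$ and $N$ depend only on $\gamma_0$.
\end{theorem}

\begin{corollary}\label{cor:ex}
The corona theorem holds in each of the following domains.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A hyperbolic domain in $\C$ whose universal covering $F$ satisfies $\log F'\in\BMOA(\D)$.
\item A component of $\Cbar\setminus K$, where $K$ has positive diameter and satisfies \eqref{eq:density}.
\item The complement of a square Cantor set whose contraction ratios lie in $[\lambda,1/2)$ for some $\lambda>1/4$, for instance the product of two middle-third Cantor sets.
\end{enumerate}
\end{corollary}

Garnett and Jones \cite{GJ} removed the homogeneity assumption for subsets of a line, and Moore \cite{Mo} did so for subsets of smooth curves. These results are not contained in Theorem~\ref{thm:corona}, and we make no claim about plane domains that fail \eqref{eq:H}.

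The main step is a substitute for the contour construction of Carleson \cite{Ca62}.

\begin{theorem}\label{thm:contour}
Let $\Omega$ satisfy \eqref{eq:H}, let $f\in H^\infty(\Omega)$ with $\|f\|_\infty\le1$, and let $0<\delta\le1$. For every $u\in C_c^\infty(\Omega)$ there is a set $P$, polygonal near the support of $u$, such that $\{|f|\ge\delta\}\subset P\subset\{|f|\ge e^{-3}\delta\}$ and
\[
\int_{\partial P}|u|\,ds\le C\delta^{-N}\int_\Omega|\db u|\,dxdy .
\]
\end{theorem}

By duality this gives an extension theorem, from which Theorem~\ref{thm:corona} follows by induction.

\begin{theorem}\label{thm:ext}
With $\Omega$, $f$ and $\delta$ as above, let $h$ be analytic and $|h|\le1$ on $U=\{|f|<\delta\}$. Then there is $H\in H^\infty(\Omega)$ with $\|H\|_\infty\le C\delta^{-N}$ and $|H-h|\le C\delta^{-N}|f|$ on $U$.
\end{theorem}

A contour as in Theorem~\ref{thm:contour} is easy to find if $\Omega$ can be cut into simply connected pieces along curves whose total length in the metric $|u|\,ds$ is controlled by $\int|\db u|$. In general this is impossible. We first construct a step function $a$, with a short jump set, which approximates $f$ on those parts of each disc that carry most of the mass of $u$. We then show that the remaining set, where $f$ is far from $a$, \emph{can} be cut economically. The reason is that a closed curve in this set surrounds a disc on which the approximation fails, or else a much larger part of the boundary of the set. The outcome is an inequality between the contours at three levels, which is solved by a maximum principle.

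Section~\ref{sec:pre} fixes the notation, and Section~\ref{sec:sc} deals with simply connected domains. The step function is constructed in Section~\ref{sec:step} and the cuts in Section~\ref{sec:St}. The three theorems are proved in Section~\ref{sec:proofs}, and the corollary in Section~\ref{sec:ex}.

The letters $C$ and $c$ stand for positive constants that depend only on $\gamma_0$ and on any parameters shown as subscripts. They may vary, and they also occur as exponents.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Integrals without a specified measure are taken with respect to area, and $\|\nu\|$ is the total variation of $\nu$. For a disc $\Delta$ of radius $r$, the concentric disc of radius $\lambda r$ is $\lambda\Delta$, and $m_\Delta(g)=r^{-1}\int_\Delta|g|$. The Cauchy transform $\mathcal C\nu=\nu*(\pi z)^{-1}$ satisfies
\begin{equation}\label{eq:cauchy}
\int_S|\mathcal C\nu|\le C\|\nu\|\,|S|^{1/2}.
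\end{equation}
In particular, if $\db g$ is a measure on $\Delta$, then $m_\Delta(g-h)\le C|\db g|(\Delta)$ for some analytic $h$.

A \emph{polygonal set} is a finite union of triangles, up to edges. A \emph{step function} takes finitely many values, each on a polygonal set. Given $u\in C_c^\infty(\Omega)$, we write $|\Sigma|_u=\int_\Sigma|u|\,ds$, and $J(a)=|\Sigma|_u$ when $\Sigma$ is the jump set of a step function $a$. Let $0\le\varphi\le1$ be Lipschitz on a polygonal set $S$. Piecewise affine approximation and the coarea formula give a polygonal set between $\{\varphi=1\}$ and $\{\varphi>0\}$ whose boundary inside $S$ has $u$-length at most $C\int_S|\nabla\varphi||u|$, up to an arbitrarily small error.

\subsection{A local estimate}
From now until Section~\ref{sec:ex} we assume \eqref{eq:H}. A bounded analytic function is nearly constant in the middle of an annulus of large modulus. Hence $E$ is uniformly perfect, and $E\cap\overline D(x,r)$ has logarithmic capacity at least $cr$ for $x\in E\cap\C$ and $r>0$ \cite{Po79}.

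For any domain $U$, the number $c_U(w)$ is the analytic capacity of the image of $\Cbar\setminus U$ under $1/(z-w)$. The capacity of a continuum is at least a quarter of its diameter. Thus
\begin{equation}\label{eq:continuum}
c_U(w)\ge c/\dist(w,K)
\end{equation}
if $K\subset\C\setminus U$ is a continuum with $\diam K\ge\frac14\dist(w,K)$.

The next lemma uses Ahlfors functions to improve the decay of the Cauchy kernel, as in rational approximation \cite{Vi} and in \cite{Ha}.

\begin{lemma}\label{lem:local}
There is a constant $L$ with the following property. Let $\Delta=D(w_0,d/4)$, where $d=d(w_0)>0$. Let $g$ be bounded on $L\Delta$ and vanish near $E$, and let $\db g$ be a measure. Then, for $n\ge1$,
\[
m_\Delta(g)\le C^n\bigl(s+|\db g|(2\Delta)\bigr)+C2^{-n}m_{L\Delta}(g),
\]
where $s$ is the supremum of $|\int\chi F\,\db g|$ over $F$ in the unit ball of $H^\infty(\Omega)$ and $\chi$ supported in $L\Delta$ with $\Lip\chi\le1/d$.
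\end{lemma}

\begin{proof}
For $w\in\Delta$ let $h$ be extremal for $c_\Omega(w)$, and put $k(z)=h(z)/(h'(w)(z-w))$. Then $k(w)=1$ and $|k(z)|\le C\min\{1,d/|z-w|\}$. Choose $L$ so that $|k|\le1/2$ outside $\frac12L\Delta$. Let $\chi$ and $\chi_0$ be standard cutoffs, equal to $1$ on $\frac12L\Delta$ and $\frac32\Delta$ and supported in $L\Delta$ and $2\Delta$, respectively. For almost every $w$,
\[
\pi g(w)=\int\frac{k^n\chi_0}{w-z}\,\db g+\int\frac{k^n(\chi-\chi_0)}{w-z}\,\db g+\int\frac{k^ng\,\db\chi}{w-z}.
\]
The middle term is at most $C^ns/d$. Integration over $w\in\Delta$ gives the assertion.
\end{proof}

The proof uses \eqref{eq:H} only on $\Delta$. By \eqref{eq:continuum} it also applies to the complement of an arc whose diameter is comparable to its distance from $w_0$.

\subsection{Whitney squares and fields}
A \emph{square} is a maximal closed dyadic square $W$ with $\dist(W,E)\ge100\ell(W)$, where $\ell(W)$ is the side length. Two squares are \emph{neighbors} if they meet, and then their sides differ by a factor at most $2$. This defines a connected graph of bounded degree. We write $\mathcal U_\rho(W)$ for the set of squares within graph distance $\rho$ of $W$.

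\begin{lemma}\label{lem:squares}
For all $n$ and $A$ there are $k$ and $\rho$, with $2^k\ge A$, such that every $\mathcal U_\rho(W)$ contains $n$ squares of side $\ell'=2^{-k}\ell(W)$ that lie within distance $C\ell(W)$ of $W$ and are $A\ell'$ apart. Here $C$ does not depend on $n$ or $A$.
\end{lemma}

\begin{proof}
Let $\ell(W)=1$. Uniform perfectness gives $n$ points of $E$ within distance $C$ of $W$ that are $c_n$ apart. Choose $z\in W$ at distance at least $c_n'$ from every line through two of them. Outside $D(z,1)$, the segments from $z$ to these points are $c_n''$ apart. On each segment take the first square of side $2^{-k}$, with $k$ large.
\end{proof}

A \emph{field} is a bounded function $V\ge0$ with compact support in $\Omega$, together with a finite measure $\nu_V$, such that on each simply connected subdomain of $\Omega$ we have $V=|v|$ for some $v$ with $|\db v|\le\nu_V$. The \emph{weight} of a square is $w(W)=\ell(W)^{-1}\int_{3W}V$. Only finitely many weights are positive. A family $\T$ of squares is \emph{connecting} if $E\cup\bigcup\T$ is connected, and we set
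\[
\St(V)=\min\Bigl\{\sum_{W\in\T}w(W):\T\text{ is connecting}\Bigr\}.
\]
If $\T$ is connecting, the components of $\Omega_\T=\Omega\setminus\bigcup\T$ are simply connected. Let $0\le\chi_\T\le1$ vanish on $\bigcup_\T\frac32W$, equal $1$ outside $\bigcup_\T2W$, and satisfy $|\nabla\chi_\T|\le C/d$. Then $\chi_\T V=|v|$ for a function $v$ with compact support in $\Omega_\T$, and
\begin{equation}\label{eq:cutoff}
\|\db v\|\le\|\nu_V\|+C\sum_{\T}w(W).
\end{equation}

\section{Estimates in simply connected domains}\label{sec:sc}

If $\phi$ maps the upper half-plane $\Hp$ conformally onto $D$, we transfer a function $v$ on $D$ to $h=(v\circ\phi)\phi'$. This preserves $\|\db v\|$ and integrals of the form $\int|\nabla\varphi||v|$. In this section $h$ is bounded with compact support in $\Hp$, $\db h$ is a measure, and $y=\Im z$. Let $A_\rho(z)$ be the mean of $|h|$, with respect to hyperbolic area, over the hyperbolic disc of center $z$ and radius $\rho$.

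\begin{lemma}\label{lem:means}
There is an absolute constant $C_0$ with the following property. Let $0<r\le1\le\rho$, and let $z_j$ be points with $A_\rho(z_j)>C_0A_r(z_j)$ whose hyperbolic discs of radius $r$ have bounded overlap. Then $\sum_jA_\rho(z_j)\Im z_j\le C_{r,\rho}\|\db h\|$.
\end{lemma}

\begin{proof}
Put $X=A_{\rho+1}-A_{r/2}$. Since $y$ is harmonic, Fubini's theorem gives $\int X/y=0$. The means of a subharmonic function increase with the radius. Hence, by \eqref{eq:cauchy}, $yX(z)\ge-C_{r,\rho}|\db h|(\Delta_z)$, where $\Delta_z$ is the hyperbolic disc of radius $\rho+2$ about $z$. It follows that $\int|X|/y\le C_{r,\rho}\|\db h\|$. If $C_0$ is large, then $X\ge cA_\rho(z_j)$ within distance $r/2$ of $z_j$.
\end{proof}

Let $F$ be analytic with $|F|\le1$, and let $x\ge1$. A \emph{cutoff for $F$ at level $x$} is a locally Lipschitz function $0\le\varphi\le1$ that equals $1$ where $|F|\ge e^{-x}$ and $0$ where $|F|\le e^{-x-1}$. One example is $\varphi_0=\min\{1,(\log|F|+x+1)^+\}$. If $F$ is analytic on $10\Delta$, then
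\begin{equation}\label{eq:phi0}
\int_\Delta|\nabla\varphi_0||v|\le Cx^2\bigl(m_{2\Delta}(v)+|\db v|(2\Delta)\bigr).
\end{equation}
Indeed, let $\Delta$ have radius $1$ and suppose that $\nabla\varphi_0\not\equiv0$ on $\Delta$. By the Poisson--Jensen formula, $F$ has at most $Cx$ zeros $z_i$ in $4\Delta$, and $|F'/F|\le Cx+\sum|z-z_i|^{-1}$ on $\Delta$. Moreover $|z-z_i|\ge ce^{-x}$ where $\nabla\varphi_0\ne0$. Thus $\int_\Delta|\nabla\varphi_0|/|z-\zeta|\le Cx^2$ for all $\zeta$, and \eqref{eq:phi0} follows from the Cauchy--Pompeiu formula.

The next lemma adapts the stopping time argument of Varopoulos and Garnett \cite[Section~VIII.6]{Ga}. The polynomial dependence on $x$ will be important.

\begin{lemma}\label{lem:sc}
Let $D\subsetneq\C$ be simply connected, let $F$ be analytic in $D$ with $|F|\le1$, and let $v$ be bounded with compact support in $D$. There is a cutoff $\varphi$ for $F$ at level $x$ with $\int|\nabla\varphi||v|\le Cx^5\|\db v\|$.
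\end{lemma}

\begin{proof}
We work in $\Hp$. For an interval $I$ let $Q_I=I\times(0,|I|]$, let $W_I$ be the upper half of $Q_I$, and let $W_I^*$ be a fixed hyperbolic neighborhood of $W_I$. We use the dyadic subintervals of an interval whose box contains the support of $h$ in its interior. A family of intervals has \emph{packing} $\Lambda$ if its members contained in any dyadic $I_0$ have total length at most $\Lambda|I_0|$. For such a family,
\begin{equation}\label{eq:embed}
\sum_I|I|^{-1}\int_{W_I^*}|h|\le C\Lambda\|\db h\|.
\end{equation}
To see this, let $h_2=\frac1\pi\int\bigl(\frac1{z-\zeta}-\frac1{z-\bar\zeta}\bigr)\db h(\zeta)$. For $h_2$ the estimate follows by integrating the kernel. The difference $h-h_2$ lies in $H^1(\Hp)$, with norm $\int_\R|h_2|\le2\|\db h\|$, and Carleson's embedding theorem applies to it.

Let $U=\min\{-\log|F|,x+2\}$ and $\alpha_I^2=\int_{W_I^*}|\nabla U|^2$. The function $(x+2-U)^2$ is bounded and subharmonic, with Laplacian at least $2|\nabla U|^2$. Hence $\sum_{I\subset I_0}\alpha_I^2|I|\le Cx^2|I_0|$. Let $\tilde U$ be a smooth radial hyperbolic average of $U$. It is superharmonic, $y|\nabla\tilde U|\le Cx$, and $y|\nabla\tilde U|\le C\alpha_I$ on $W_I$. We also have
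\begin{equation}\label{eq:osc}
|U-\tilde U|\le C\alpha_I\sqrt x+\tfrac1{10}\quad\text{on }W_I.
\end{equation}
This is because $y|\nabla U|\le Ce^x$, while the means of $U$ over concentric discs of radii $ce^{-x}y$ and $cy$ differ by at most $C\alpha_I\sqrt x$. Set
\[
M_I=\frac1{|I|}\int_{\partial Q_I\cap\Hp}(\tilde U\,\partial_ny-y\,\partial_n\tilde U)\,ds .
\]
By Green's formula on $W_I$, this is a dyadic supermartingale, and $|M_I|\le Cx$. On $W_I$ we have $|M_I-\tilde U|\le C\beta_I$, where $\beta_I=\sum_{I'}\alpha_{I'}|I'|/|I|$ and $I'$ runs over the dyadic subintervals that share an endpoint with $I$. Since $\beta_I^2\le C\sum_{I'}\alpha_{I'}^2(|I'|/|I|)^{3/2}$, the intervals with $\beta_I>cx^{-1/2}$ have packing $Cx^3$.

Stop and restart whenever $M_I$ has changed by more than $1/10$. By the Doob decomposition, the stopping intervals have packing $Cx^2$. Call $I$ bad if $\beta_I>cx^{-1/2}$ or if $W_I$ touches the boundary of a stopping box. On any other $W_I$, the function $U$ is within $1/4$ of the last stopped value of $M$, by \eqref{eq:osc}. Put $\varphi_1=1$ there if this value is less than $x+\frac12$, and $\varphi_1=0$ otherwise. Let $\varphi=\eta\varphi_0+(1-\eta)\varphi_1$, where $\eta=1$ near the bad $W_I$, $\eta=0$ outside slight enlargements of them, and $|\nabla\eta|\le C/y$. Outside the top box take $\varphi=\varphi_0$. The estimate follows from \eqref{eq:phi0} and \eqref{eq:embed}.
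\end{proof}

\begin{proposition}\label{prop:field}
Let $V$ be a field, $\T$ a connecting family, and $F\in H^\infty(\Omega)$ with $|F|\le1$. There is a cutoff $\varphi$ for $F$ at level $x$ with $\int|\nabla\varphi|V\le Cx^5\bigl(\|\nu_V\|+\sum_\T w(W)\bigr)$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:sc} and \eqref{eq:cutoff} give a cutoff $\varphi_1$ on $\Omega_\T$ that is suitable for $\chi_\T V$. Take $\varphi=\chi_\T\varphi_1+(1-\chi_\T)\varphi_0$, and use \eqref{eq:phi0} on the sets $2W$ with $W\in\T$.
\end{proof}

\section{Approximation by step functions}\label{sec:step}

Fix $u\in C_c^\infty(\Omega)$ such that $\nu=\db u\,dxdy$ has norm $1$, a polygonal neighborhood $\Omega_0\Subset\Omega$ of its support, and $f\in H^\infty(\Omega)$ with $\|f\|_\infty\le1$. The \emph{net discs} of generation $k\in\mathbb Z$ are the discs of radius $r=2^{-k}$ centered at the points of a maximal $r/10$-separated subset of $E\cap\C$. Let $R$ be a constant that is large in terms of $L$. For a net disc $B$ of radius $r$ put
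\[
M(B)=r^{-1}\int_{10RB}|u|,\qquad \mu(B)=r^{-1}\int_{3RB}|u|.
\]

\begin{proposition}\label{prop:step}
For every small $\eps>0$ there is a step function $a$ on $\Omega_0$ with $|a|\le\|f\|_\infty$ and $J(a)\le\eps^{-C}$, such that the numbers
\[
\mathcal D(B)=\bigl(m_B((f-a)u)-\eps M(B)\bigr)^+
\]
satisfy $\sum_B\mathcal D(B)\le\eps^{-C}$, the sum being taken over all net discs.
\end{proposition}

It is enough to prove this with $C\eps M(B)$ in place of $\eps M(B)$. The bound on $|a|$ can be arranged at the end by projection. We use parameters $\eps\gg\kappa\gg\theta\gg\delta$, each comparable to a sufficiently high fixed power of the preceding one, where $\theta$ is a power of $2$. We discard all discs above some radius, chosen so that the sum of their $M(B)$ is at most $1$. Only finitely many of the operations below affect $\Omega_0$.

\subsection{A greedy construction}
Let $\mathcal K$ be the product of the closed unit balls of $H^\infty(\Omega)$ and $\C^8$. For $(F,\xi)\in\mathcal K$, with $\xi=(\xi_0,\dots,\xi_7)$, set
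\[
\mathbf f_F=(F,Ff,Ff^2,Ff^3,1,f,f^2,f^3),\qquad\Phi(F,\xi)=10F+\langle\mathbf f_F,\xi\rangle .
\]
A \emph{state} is a locally Lipschitz map $z\mapsto s_z=(F_z,\xi_z)\in\mathcal K$. Its \emph{energy} $\Re\int\Phi(s_z)(z)\,d\nu(z)$ is bounded by an absolute constant. A \emph{move} on a net disc $B$ of radius $r$ replaces $s_z$ by $s_z+\chi(z)(s'-s_z)$, where $s'\in\mathcal K$, and where $0\le\chi\le1$ is supported in $RB$ with $\Lip\chi\le1/r$.

Start with the state $0$ and inspect the net discs in order of decreasing radius. If $M(B)>0$ and some move on $B$ increases the energy by at least $\delta M(B)$, make one such move and call $B$ \emph{selected}. The sum of $M(B)$ over the selected discs is at most $C/\delta$. At any time,
\begin{equation}\label{eq:grad}
|\nabla s_z|\le C\sum r_j^{-1}\mathbf 1_{RB_j}(z),
\end{equation}
where the $B_j$ are the discs selected so far and the $r_j$ are their radii.

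Call $B$ \emph{still} if no selected $B_j$ with $r\le r_j\le r/\delta$ has $RB_j\cap RB\ne\emptyset$. Call it \emph{quiet} if it is still, $M(B)>0$, and
\begin{equation}\label{eq:quiet}
\sum_{B'}(r'/r)^{1/2}\mu(B')+\int_{10RB}(d/r)^{1/2}\,d|\nu|\le\delta M(B),
\end{equation}
where $B'$ runs over the discs of radius $r'\le r$ that meet $10RB$ and are not still. If $B$ is not still because of $B_j$, then $3RB\subset10RB_j$, and each $B_j$ accounts for at most $C\delta^{-2}$ such discs. Summing the left side of \eqref{eq:quiet} over $B$ produces geometric series. Therefore
\begin{equation}\label{eq:nonquiet}
\sum_{B\text{ not quiet}}\mu(B)\le\delta^{-C}.
\end{equation}

Whenever a single disc $B$ is discussed, we normalize $r=M(B)=1$, and $(F,\xi)$ denotes the state at its center when it is inspected. A vector $\hat\xi$ is \emph{admissible} for $B$ if $|\hat\xi-\xi|\le C\delta$. To any $\hat\xi$ we attach a sign and numbers $c_0=1,c_1,c_2,c_3$ as follows. Choose the sign so that $|\hat\xi_0\pm2\hat\xi_4|\ge|\hat\xi_0|$. For $j=1,2,3$ put
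\[
c_j=\frac{\hat\xi_j\pm2\hat\xi_{j+4}}{\hat\xi_0\pm2\hat\xi_4}\quad\text{if }|\hat\xi_0|\ge\tfrac1{10},\qquad c_j=0\quad\text{otherwise}.
\]
Let $G=F\pm2$, so that $1\le|G|\le3$. Finally, write $\|\chi\|_*=\sup_{\|F_1\|_\infty\le1}|\int\chi F_1\,d\nu|$, where $F_1\in H^\infty(\Omega)$. Integration by parts gives $\|\chi\|_*\le\int|\nabla\chi||u|$.

\begin{lemma}\label{lem:still}
Let $B$ be still and $\hat\xi$ admissible. If $\chi,\psi$ are supported in $RB$ and $|\chi|\le\psi$, then, up to errors of at most $C\delta^{1/4}(\Lip\chi+\Lip\psi)$,
\[
\|\chi\|_*\le C\Re\int\psi F\,d\nu\le C\Bigl|\int\psi G\,d\nu\Bigr|,\qquad
\int\chi(f^j-c_j)G\,d\nu=0\quad(j\le3).
\]
\end{lemma}

\begin{proof}
Let $\psi\ge0$ with $\Lip\psi\le1$. By \eqref{eq:grad}, the state has gradient $O(\delta)$ on $RB$. Integrating by parts, we see that the move with cutoff $t\psi$ changes the energy by
\[
t\Re\int\psi\,D\Phi(F,\xi)\bigl(s'-(F,\xi)\bigr)\,d\nu+O(t^2+\delta).
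\]
Since $B$ is not selected, the choice $t=\sqrt\delta$ shows that the real part of this integral is at most $C\sqrt\delta$ for every $s'\in\mathcal K$.

Varying $F$ to $F_1$ gives the integrand $\psi(F_1-F)(10+q)$, where $q\in H^\infty(\Omega)$ and $|q|\le2$. Hence $8\|\psi\|_*\le10\Re\int\psi F\,d\nu+2\|\psi\|_*+C\sqrt\delta$, and
\begin{equation}\label{eq:positive}
\|\psi\|_*\le2\Re\int\psi F\,d\nu+C\sqrt\delta .
\end{equation}
Split $\chi$ into its four nonnegative parts $\chi_i$, and apply \eqref{eq:positive} to $\chi_i$ and to $\psi-\chi_i$. This gives the first inequality.

Put $\mathbf m=\int\psi\,\mathbf f_F\,d\nu$. Varying $\xi$ gives $|\mathbf m|-\Re\langle\mathbf m,\xi\rangle\le C\sqrt\delta$, so that $\mathbf m=|\mathbf m|\hat\xi+O(\delta^{1/4})$. If $|\hat\xi_0|\ge1/10$, the remaining assertions follow, the last one by linearity. Otherwise \eqref{eq:positive} and $|\mathbf m|\le3\|\psi\|_*$ give $\|\psi\|_*\le C\delta^{1/4}$, and they are trivial.
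\end{proof}

\begin{lemma}\label{lem:ui}
If $B$ is quiet, then $\int_{\frac12RB}d^{-1/2}|u|\le C$.
\end{lemma}

\begin{proof}
Let $\psi$ be a standard cutoff equal to $1$ on $\frac12RB$ and supported in $\frac34RB$, and let $S=\int\psi d^{-1/2}|u|<\infty$. For the net discs $B'$ of generation $k$, with centers $x_{B'}$, choose $\chi_{B'}\ge0$ supported in $B'$ with $\Lip\chi_{B'}\le C2^k$, whose sum is at most $1$ and equals $1$ on $\{d<2^{-k-2}\}$. Let $F^k(z)=F_z(z)$ for the state at the end of generation $k$, and put
\[
\sigma(B')=\Re\int\chi_{B'}F^k\,d\nu+C\delta^{1/4}M(B')+C\mu(B')\mathbf 1_{\{B'\text{ not still}\}}.
\]
Then $0\le\sigma(B')\le CM(B')$, and $\|\chi\chi_{B'}\|_*\le C\sigma(B')$ if $|\chi|\le1$ and $\Lip\chi\le2^k$. This follows from Lemma~\ref{lem:still} if $B'$ is still, and from integration by parts if it is not.

Apply Lemma~\ref{lem:local} to discs that cover $\{d\asymp2^{-k}\}$, multiply by $2^{-k/2}\psi$, and sum over $k\ge k_0$, where $k_0$ is a large constant. The first $k_0$ generations contribute at most $C$ to $S$. Moving the points at which $\psi$ is evaluated by $C2^{-k}$ also costs at most $C$ in total. The terms involving $|\nu|$ on $\{d\asymp2^{-k}\}$ are bounded by \eqref{eq:quiet}. We obtain
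\[
S\le C^n\Bigl(1+\sum_{k\ge k_0}2^{-k/2}\sum_{B'}\psi(x_{B'})\sigma(B')\Bigr)+C2^{-n}S.
\]
The function $\psi_k=\psi+\sum_{B'}(\psi(x_{B'})-\psi)\chi_{B'}$ has Lipschitz constant at most $C$, and it equals $\sum\psi(x_{B'})\chi_{B'}$ on $\{d<2^{-k-2}\}$. By \eqref{eq:grad}, $|\int\psi_kF^kd\nu|\le C+C\sum\mu(B_j)$, where the sum is over the selected discs with $2^{-k}\le r_j\le1$ that meet $10RB$. Hence \eqref{eq:quiet} bounds the double sum by $C+C\delta^{1/4}S$. Fix $n$ large and use that $\delta$ is small.
\end{proof}

We record two consequences for a quiet disc. Let $\phi_\lambda$ be a radial mollifier of radius $\lambda\le1$, and let $g$ be the product of $u$ and a function in $H^\infty(\Omega)$ of norm at most $C$. Using Lemma~\ref{lem:ui} on $\{d<3\lambda\}$, and \eqref{eq:cauchy} and \eqref{eq:quiet} elsewhere, we get
\begin{equation}\label{eq:moll}
\|g-g*\phi_\lambda\|_{L^1(\frac14RB)}\le C\lambda^{1/2},\qquad\text{and hence}\qquad\int_S|u|\le C|S|^c\quad(S\subset\tfrac14RB).
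\end{equation}
Next, let $\varrho\le R/4$ be a constant, let $p$ be analytic on $\varrho B$ with $|p|\le C$, and let $\tau\ge\delta$. If $\|\chi p\|_*\le\tau\Lip\chi$ for all $\chi$ supported in $\varrho B$, then
\begin{equation}\label{eq:holder}
\|pu\|_{L^1(\varrho B/2L)}\le C\tau^c.
\end{equation}
Indeed, Lemmas~\ref{lem:local} and~\ref{lem:ui} bound the left side by $C\lambda^{1/2}+C\lambda^{-C}(C^n\tau+2^{-n})$ for all $\lambda$ and $n$.

\subsection{One or two values}
Let $\mathcal L$ be the linear functional on cubic polynomials with $\mathcal L(t^j)=c_j$, and put $q_j=\mathcal L((t-c_1)^j)$. We say that $\hat\xi$ has \emph{type I} if $|q_2|\le\kappa$, and \emph{type II} otherwise. For type II set
\[
\alpha=q_3/q_2,\qquad\Pi(t)=(t-c_1)^2-\alpha(t-c_1)-q_2 ,
\]
so that $\mathcal L(\Pi)=\mathcal L((t-c_1)\Pi)=0$. Write $g=Gu$ and $\tilde f=f-c_1$.

\begin{lemma}\label{lem:two}
Let $B$ be quiet and $\hat\xi$ admissible. For type I we have $\int_B|\tilde fu|\le\eps$. For type II there is an analytic function $p$ on $4B$ with $|p|\le C$ such that
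\[
\tilde fg-p,\qquad q_2g-(\tilde f-\alpha)p,\qquad\Pi(f)p
\]
have norm at most $\kappa^{-C}\delta^c$ in $L^1(4B)$.
\end{lemma}

\begin{proof}
All norms are $L^1$ norms on discs concentric with $B$. These discs shrink by a fixed factor a bounded number of times, and $R$ is chosen so that they contain $4B$. By Lemma~\ref{lem:still}, $|\db((f^j-c_j)g)*\phi_\lambda|\le C\delta^{1/4}\lambda^{-3}$. Take $\lambda=\delta^{1/20}$ in \eqref{eq:moll}. It follows that each $(f^j-c_j)g$ is within $C\delta^c$ of an analytic function bounded by $C$.

We claim that if $p,q$ are analytic and bounded by $C$, and $\tau\ge\delta$, then
\begin{equation}\label{eq:notmero}
\|pg-q\|\le\tau\quad\Longrightarrow\quad\|pg\|\le C\tau^c.
\end{equation}
For a standard cutoff $\psi$ we have $\int\psi|p|^2G\,d\nu=\int\psi\bar p\,\db(pg-q)=O(\tau)$. If $|\chi|\le\psi$, then $|\chi p|\le\psi(\tau^{1/8}+\tau^{-1/8}|p|^2)$. Lemma~\ref{lem:still} gives $\|\chi p\|_*\le C\tau^{1/8}(1+\Lip\chi)$, and \eqref{eq:holder} proves the claim.

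Write $X\approx Y$ if $\|X-Y\|\le C\kappa^c$ for type I, and if $\|X-Y\|\le\kappa^{-C}\delta^c$ for type II. In both cases $\tilde fg\approx p$ with $p$ analytic.

For type I we also have $\tilde f^2g\approx p_2$ with $p_2$ analytic. On $\{|g|\le T\}$ use
\[
p_2g-p^2=g(p_2-\tilde f^2g)+(\tilde fg-p)(\tilde fg+p),
\]
and on $\{|g|>T\}$ use \eqref{eq:moll}. A suitable $T$ gives $p_2g\approx p^2$. By \eqref{eq:notmero}, $p^2\approx0$, and so $\tilde fg\approx0$.

For type II we have $\Pi(f)g\approx p_0$ and $\tilde f\Pi(f)g\approx p_1$, with $p_0,p_1$ analytic and bounded by $C/\kappa$. Thus $\tilde fp_0\approx p_1$ and $q_2g\approx(\tilde f-\alpha)p-p_0$. Multiplication by $p_0$ gives $q_2p_0g\approx(p_1-\alpha p_0)p-p_0^2$. By \eqref{eq:notmero}, $p_0g\approx0$. Hence $p_0^2\approx\Pi(f)p_0g\approx0$, so $p_0\approx0$, and the assertions follow.
\end{proof}

Call a quiet disc $B$ of radius $r$ \emph{solid} if the mean of $|u|$ over every disc of radius $\theta r$ centered in $B$ is at least $\kappa^3M(B)/r$. For type II, Lemma~\ref{lem:two} says that $c|p|\le|u|\le C\kappa^{-2}|p|$ up to a negligible error in $L^1$. Since $|p'|\le C$ on $3B$, we obtain the following facts for any fixed $A\ge6$, provided that $\theta\ll\kappa^A$.
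\begin{enumerate}[label=(S\arabic*)]
\item If $B$ is solid, then $|p|\ge\kappa^6$ on $B$.
\item If $z\in B$ and $|p(z)|\ge\kappa^A$, then every net disc $B'\ni z$ of radius $\theta$ satisfies $\int_{B'}|u|\ge\theta^3$, and $B'$ is solid if it is quiet.
\end{enumerate}
If $\int_B|u|>\eps$, then $\sup_B|p|\ge\kappa^3$. As $E\cap\frac12B$ has logarithmic capacity at least $c$, the two-constants theorem then gives $z\in E\cap B$ with $|p(z)|\ge\kappa^A$, for a suitable constant $A$. We fix this $A$.

\subsection{The step function}
\begin{proof}[Proof of Proposition~\ref{prop:step}]
We construct a function $0\le\eta\le1$, starting from $0$. After the moves of each generation, do the following. First, for each solid disc $B$ of this generation in turn, if $\eta<3/4$ at its center, \emph{raise} $\eta$ to $\eta+\chi(1-\eta)$, where $\chi$ is a standard cutoff equal to $1$ on $\frac12B$ and supported in $B$. Then, for each disc $B$ of this generation that is not quiet, multiply $\eta$ by a standard cutoff equal to $0$ on $RB$ and to $1$ outside $2RB$. Call the discs used in either operation \emph{marked}. The analogue of \eqref{eq:grad} holds for $\eta$, with the sets $2RB_j$ for marked $B_j$.

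The quantity $\Re\int\eta(z)F_z(z)\,d\nu$ lies in $[-1,1]$. A move or a multiplication on $B$ changes it by at most $C\mu(B)$. In a raise, $\psi=\chi(1-\eta)$ is at least $1/8$ on $cB$. Since $B$ is solid, Lemma~\ref{lem:still} and \eqref{eq:holder} with $p=1$ show that the raise increases this quantity by at least $\kappa^CM(B)$. With \eqref{eq:nonquiet} we conclude that
\begin{equation}\label{eq:marked}
\sum_{B\text{ marked}}\mu(B)\le\delta^{-C}.
\end{equation}
The final functions therefore satisfy $\int(|\nabla\xi_z|+|\nabla\eta|)|u|\le\delta^{-C}$. Round $\xi_z$ to a suitably translated grid of mesh $\delta$. By the coarea formula we obtain a step function $\hat\xi$ on $\Omega_0$ with $|\hat\xi(z)-\xi_z|\le C\delta$, and a polygonal set $Q$ between $\{\eta\ge1/2\}$ and $\{\eta>0\}$, such that $J(\hat\xi)+|\partial Q|_u\le\delta^{-C}$.

We claim that if $z\in Q$ and $\hat\xi(z)$ has type II, then its polynomial $\Pi$ satisfies
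\begin{equation}\label{eq:nearroot}
|\Pi(f(z))|\le\eps^2/10 .
\end{equation}
Let $B_1$ be the last disc containing $z$ on which $\eta$ was raised. Since $\eta(z)>0$, every disc $B$ of the same or a later generation with $z\in RB$ is quiet. Hence the state at $z$ no longer changes, and $\hat\xi(z)$ is admissible for all these discs. Starting from $B_1$, use (S1) and (S2) to pass from a solid disc of radius $r$ containing $z$ to one of radius $\theta r$, for as long as $d(z)<\theta r/4$. Normalize the last disc. Then $D(z,\theta/8)\subset\Omega$, and $|p|\ge\kappa^6/2$ there. Lemma~\ref{lem:two} and the mean value inequality for $\Pi(f)$ give \eqref{eq:nearroot}.

If $z\notin Q$ or $\hat\xi(z)$ has type I, put $a(z)=c_1$. Otherwise let $a(z)$ be the root of $\Pi$ nearest to $f(z)$, except that we use one fixed root if the two roots are within $\eps$ of each other. By \eqref{eq:nearroot}, the choice of the root is locally constant and $|f(z)-a(z)|\le2\eps$ at these points. Thus $a$ is a step function and $J(a)\le\delta^{-C}$.

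For a net disc $B$ of radius $r$ let $e(B)=r^{-1}\sum\int_{3RB_1}|u|$, where $B_1$ runs over the marked discs of radius at most $r/\delta$ with $2RB_1\cap2B\ne\emptyset$. By \eqref{eq:marked}, $\sum e(B)\le\delta^{-C}$. It remains to show that $m_B((f-a)u)\le C\eps M(B)$ whenever $e(B)<\delta M(B)$ and $m_B(u)>\eps M(B)$.

Normalize such a disc $B$. No disc $B_1$ in the sum has radius at least $1$, since then $3RB_1\supset B$. So $B$ is quiet, and at the end of its generation $\eta$ oscillates by $O(\delta)$ on $2B$. Within $B$, later changes of the state and of $\eta$ take place on a set $X$ with $\int_X|u|\le\delta$. On $B\setminus X$ the function $\hat\xi$ takes boundedly many values, all admissible. Those of type I contribute at most $C\eps$, by Lemma~\ref{lem:two}.

Suppose that a value of type II occurs. Choose $z\in E\cap B$ with $|p(z)|\ge\kappa^A$, and $B'\ni z$ as in (S2). Since $\theta^3>\delta$, no marked $B_1$ with radius in $[\theta,1]$ has $2RB_1\cap B'\ne\emptyset$. Hence $B'$ is solid but unmarked, and $\eta\ge3/4$ at its center already at the end of the generation of $B$. It follows that $\Omega_0\cap B\setminus X\subset Q$, where the values of type II give $|f-a|\le2\eps$.
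\end{proof}

\section{Connecting the complement}\label{sec:St}

The purpose of this section is to prove the following estimate.

\begin{proposition}\label{prop:St}
Let $\Gamma$ be large, and let $a$ be given by Proposition~\ref{prop:step} with $\eps=\Gamma^{-4}$. Let $P\subset\Omega_0$ be a polygonal set on which $|f-a|\ge\Gamma^{-1}$. Let $V$ be a field that vanishes outside $P$ and satisfies $\Gamma^{-1}|u|\le V\le\Gamma|u|$ on $P$. Then
\[
\St(V)\le C\bigl(\|\nu_V\|+\Gamma^{-1}|\partial P|_u+\Gamma^C\bigr).
\]
\end{proposition}

Put $\N=\|\nu_V\|+\St(V)$ and fix an optimal connecting family $\T$. We shall build another connecting family, whose weight contains $\N$ only with a small coefficient.

\subsection{Regularity of the weights}
The \emph{small discs} of a square $W$ are the discs $\Delta$ of radius $\ell(W)/1000$ centered in $3W$. Let $C_2$ be a large constant. Let $\beta(W)$ be the supremum of $m_{3\Delta}(V)$ over the small discs of $W$ with $m_{3\Delta}(V)>C_2m_\Delta(V)$, or $0$ if there are none. Then
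\begin{equation}\label{eq:beta}
\sum_W\beta(W)\le C\N .
\end{equation}
Indeed, choose a nearly extremal disc $\Delta$ for each $W$. If $100\Delta$ meets $2W'$ for some $W'\in\T$, then $m_{3\Delta}(V)\le Cw(W')$. The remaining discs are handled by Lemma~\ref{lem:means} in $\Omega_\T$, together with \eqref{eq:cutoff} and Koebe's theorem. Moreover, a chain of small discs gives
\begin{equation}\label{eq:chain}
w(W')\le C_\rho\Bigl(w(W)+\sum_{\mathcal U_\rho(W)}\beta\Bigr)\qquad(W'\in\mathcal U_\rho(W)).
\end{equation}

Let $R_2$ be a large multiple of $R$.

\begin{lemma}\label{lem:good}
There are constants $n,\rho_1,C_1$ and, for every square $W$, a set of $n$ \emph{children} in $\mathcal U_{\rho_1}(W)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The children of $W$ have a common side $\ell'\le\ell(W)/R_2$, are $R_2\ell'$ apart, and lie within distance $C\ell(W)$ of $W$, with $C$ independent of $R_2$. Every square is a child of at most $n/4$ squares.
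\item Call $W$ \emph{good} if $w(W)>0$, all weights in $\mathcal U_{\rho_1}(W)$ lie between $w(W)/C_1$ and $C_1w(W)$, and the children have weight at most $w(W)/2$. Call it \emph{bad} otherwise. If $\bar w(W)$ is the largest weight in $\mathcal U_{\rho_1}(W)$, then $\sum_{W\text{ bad}}\bar w(W)\le C\N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be large, let $n=\lfloor e^{\rho/2}\rfloor$, and choose $\rho_1$ and then $C_1$ large. Lemma~\ref{lem:squares} provides provisional children, which we shall replace for most squares.

If two weights in $\mathcal U_{\rho_1}(W)$ differ by a factor greater than $C_1$, then \eqref{eq:chain} bounds $\bar w(W)$ by nearby values of $\beta$. If they do not, but $\mathcal U_{\rho_1}(W)$ contains some $W'\in\T$, then $\bar w(W)\le C_1w(W')$. These squares contribute at most $C\N$.

For any other $W$ of positive weight, pass to the half-plane by a Riemann map $\phi$ onto the component of $\Omega_\T$ that contains $W$. Let $\phi(z)$ be the center of $W$. The hyperbolic disc of radius $\rho+1$ about $z$ is mapped into the squares of $\mathcal U_{\rho_1/2}(W)$, where $\chi_\T=1$ and the distance to $\partial\Omega_\T$ is comparable to $d$. Fix a small constant $r$. By Lemma~\ref{lem:means}, the squares with $A_{\rho+1}(z)>C_0A_r(z)$ contribute at most $C_\rho\N$.

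For the rest, $A_{\rho+1}(z)\Im z\le Cw(W)$. Consider the points $\zeta$ of the hyperbolic disc of radius $\rho$ about $z$. Given $\tau>0$, if $\rho$ is large, each of the inequalities
\[
A_1(\zeta)\le CA_{\rho+1}(z),\qquad\Im\zeta\le\tau\Im z,\qquad|\phi(\zeta)-\phi(z)|\le C\ell(W)
\]
holds on $7/8$ of this disc. The first is Chebyshev's inequality. The third holds because $\log|g(\zeta)/\zeta|$ is harmonic and at least $-\log4$ for a normalized univalent function $g$ on $\D$. At these points the square containing $\phi(\zeta)$ has weight at most $CA_1(\zeta)\Im\zeta\le w(W)/2$, if $\tau$ is small. We obtain $ce^\rho$ such squares, with at most $C\rho$ different sides. Among them we choose $n$ new children as in (a), and then $W$ is good. Every square is now a child of at most $C\rho\le n/4$ squares.
\end{proof}

For $t>0$, call a square \emph{light} if $w(W)\le t$ and \emph{heavy} otherwise. A \emph{frontier square} is a light square with a heavy neighbor.

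\begin{lemma}\label{lem:growth}
Given $\rho,K\ge1$, there are $c_{\rho,K}>0$ and numbers $e(W)\ge0$ with $\sum e(W)\le\N/K+C_{\rho,K}\|\nu_V\|$ such that the following holds for all $t$. If $W$ is a frontier square and $e(W)\le t$, then all weights in $\mathcal U_\rho(W)$ are at least $c_{\rho,K}t$, and $V$ does not vanish on any domain of diameter at least $\ell(W)$ that meets $W$.
\end{lemma}

\begin{proof}
Let $e(W)=\sum(\beta(W')/K_1+K_2\nu_V(3W'))$, summed over $W'\in\mathcal U_{\rho+100}(W)$. By \eqref{eq:beta}, the bound for the sum holds if $K_1$ is large. Suppose that $W$ is a frontier square with $e(W)\le t$. By \eqref{eq:chain}, the weights in this range are at most $C't$, with $C'$ independent of $K_2$. Locally, $v$ is analytic up to an error $Ct/K_2$. Apply the three circles theorem along a chain that leads from a given disc $\Delta$, of radius comparable to $\ell(W)$, to the heavy neighbor. This gives
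\[
t\le C''\bigl(m_\Delta(V)/t+1/K_2\bigr)^{c'}t .
\]
For large $K_2$ we get $m_\Delta(V)\ge c_{\rho,K}t$, with a constant independent of $K_2$. This proves the first assertion.

A domain as in the second assertion contains an arc of diameter $c\ell(W)$ that meets $W$. If $V$ vanished on the domain, Lemma~\ref{lem:local} for the complement of this arc would give $c_{\rho,K}t\le C^nt/K_2+CC'2^{-n}t$. This is false if $n$, and then $K_2$, is large.
\end{proof}

\subsection{Faces}
Consider the union of $E$ and the light squares. It has finitely many components, and it contains $E$ in its interior. Group these components by joining each good light square with its children. We call the resulting classes the \emph{faces} at level $t$. They increase with $t$. Let $N(t)$ be the number of faces that meet $E$. In what follows $t$ runs over the powers of $2$. The next estimate is Kruskal's construction of a spanning tree, and its main term is an analogue of Widom's integral of Betti numbers \cite{Wi}.

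\begin{lemma}\label{lem:kruskal}
For large $\Lambda$ we have $\St(V)\le C\N/\Lambda+C\Lambda\sum_tt\,(N(t)-1)$.
\end{lemma}

\begin{proof}
Let $g(W)$ be the least weight of a family of squares that connects $W$ to $E$. Let $\mathsf P$ be the operator that averages over children. By Lemma~\ref{lem:good}(a) and Schur's test, its norm on $\ell^2$ is at most $1/2$. Every line of descendants of $W$ converges to a point of $E$, a step from $W'$ costs at most $C\bar w(W')$, and the weights decrease geometrically along a run of good squares. Taking square roots and averaging over the lines, we find
\[
g^{1/2}\le Cw^{1/2}+C\sum_{k\ge0}\mathsf P^k(\bar w^{1/2}\mathbf 1_{\rm bad}).
\]
Thus $g\le Cw+\tilde e$ with $\sum\tilde e\le C\N$. Call $W$ \emph{grounded} if $g(W)\le\Lambda w(W)$. Start with the family consisting of all squares of weight zero, all squares that are not grounded, and the sets $\mathcal U_{\rho_1}(W)$ for the good ones among the latter. Its weight is at most $C\N/\Lambda$.

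We enlarge this family for increasing $t$, so that afterwards the points of $E$ in each face at level $t$ are connected to each other. For small $t$ there is nothing to do. Suppose that two such points are not yet connected. They are joined within the face through $E$ and through light squares, with steps between neighbors or between a good square and a child. Label each grounded square on this path by the component that its cheapest connection to $E$ reaches. Some two successive grounded squares have different labels. Add their two connections, and also $\mathcal U_{\rho_1}(W)$ for each of the two that is good. This costs at most $C\Lambda t$ and reduces the number of components that meet $E$. At most $N(t/2)-1$ such steps occur at level $t$.
\end{proof}

For each square $W$ fix a net disc $B_W\supset3W$ of radius at most $1000\ell(W)$. A \emph{clearing} of a face, with constant $c_*$, is a square $W$ of the face such that $w(W)\ge c_*t$ and $100RB_W$ meets no heavy square. If this disc does meet a heavy square, then a segment from $W$ shows that it meets a frontier square of the same face.

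\begin{lemma}\label{lem:faces}
Given $K$, there are $\rho$ and $c_*>0$ such that the following holds, with $e$ as in Lemma~\ref{lem:growth}. If there are heavy squares at level $t$, then every face that meets $E$ has a frontier square with $e(W)>t$, or at least $cK$ bad frontier squares, or a clearing. Here $c$ does not depend on $K$.
\end{lemma}

\begin{proof}
Suppose that the face has at least $K$ frontier squares and no clearing with constant $C_1^{-2}$. The children $W_i$ of a good frontier square $W$ lie in the face and have weight at least $t/C_1^2$. Hence each $100RB_{W_i}$ meets a frontier square of the face, whose side is at most $CR\ell(W_i)\le\ell(W)/2$. We repeat this until a bad frontier square is reached, which happens within distance $CR\ell(W_i)$ of $W_i$. Let $X$ be the set of centers of the bad frontier squares of the face. Since $R_2\gg R$, there are two points of $X$ within distance $C\ell(W)$ of $W$ that are $c\ell(W)$ apart.

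Let $n(s)$ be the largest cardinality of an $s$-separated subset of $X$. Among the good frontier squares of side $\ell$, choose a fixed fraction that are $100C\ell$ apart. In a $10C\ell$-separated subset of $X$ there is at most one point near each of them, and we may replace it by two. So the number of these squares is at most $C'(n(c\ell)-n(10C\ell))$. The sum over $\ell$ is at most $C''\#X$. Hence $\#X\ge cK$.

Now suppose that the face has fewer than $K$ frontier squares, all with $e(W)\le t$. By Lemma~\ref{lem:squares} there is $\rho'=\rho'(K)$ such that every $\mathcal U_{\rho'}(W_1)$ contains $K$ squares $W'$ with disjoint discs $200RB_{W'}$. The face contains infinitely many squares, so it contains a square $W_1$ at graph distance exactly $\rho'+1$ from the heavy squares. The corresponding $W'$ lie in the face, and for one of them $100RB_{W'}$ meets no frontier square of the face. Lemma~\ref{lem:growth} with $\rho=2\rho'$ shows that this square is a clearing.
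\end{proof}

\subsection{Counting the faces}
\begin{proof}[Proof of Proposition~\ref{prop:St}]
A frontier square has $\bar w(W)>t$. So the first two alternatives of Lemma~\ref{lem:faces} contribute at most $C\N/K+C_K\|\nu_V\|$ to $\sum_tt\,(N(t)-1)$. Consider a face with a clearing $W$ such that $e\le t$ on all of its frontier squares.

Let $Z_i$ be the components of $\C\setminus\overline P$, and put $z_i=\|\db(u\mathbf 1_{Z_i})\|$. Then $\sum z_i\le1+|\partial P|_u$. Every $Z_i$ that meets $50RB_W$ is contained in the face. Otherwise it would meet a frontier square $W'$ of the face, and $\diam Z_i<\ell(W')$ by Lemma~\ref{lem:growth}. Then $3W'$ would meet $50RB_W$, and the heavy neighbor of $W'$ would meet $100RB_W$. For any disc $B\subset50RB_W$, \eqref{eq:cauchy} and the Cauchy--Schwarz inequality now give
\[
m_B(u\mathbf 1_{\C\setminus P})^2\le C\sum_{Z_i\text{ in the face}}z_i^2 .
\]
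The number of faces at level $t$ for which the left side exceeds $\Gamma^2t^2$ for some such $B$ is at most $C\sum_i\min\{1,z_i^2/(\Gamma t)^2\}$. After multiplication by $t$ and summation, these faces contribute at most $C\Gamma^{-1}\sum z_i$.

In each remaining face, $m_B(u\mathbf 1_{\C\setminus P})\le\Gamma t$ for all discs $B\subset50RB_W$. Write $m^+_B=\max\{m_B(u),2\Gamma t\}$. Suppose that $B$ is a net disc with $20RB\subset50RB_W$. Then $10RB$ is covered by boundedly many net discs of half the radius and boundedly many light squares of comparable size, and the squares contribute at most $C\Gamma t$ to $M(B)$. Thus either $M(B)\le Cm_B^+$, or one of the smaller discs $B'$ has $m_{B'}(u)>m_B^+$. Start from $B_W$ and pass to $B'$ for as long as the first alternative fails. The centers move by at most $22R$ times the initial radius in total, and the process stops because $u=0$ near $E$. We reach a net disc $B$ in the face with $M(B)\le Cm_B^+$.

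If $m_B(u)>2\Gamma t$, then $P$ carries at least half of $m_B(u)$, and
\[
\mathcal D(B)\ge\bigl(\tfrac12\Gamma^{-1}-C\Gamma^{-4}\bigr)m_B(u)\ge t/2 .
\]
Otherwise $B=B_W$, and $\mathcal D(B)\ge cc_*\Gamma^{-2}t-C\Gamma^{-3}t$. In both cases $t\le C_K\Gamma^2\mathcal D(B)$ for large $\Gamma$. At each level a disc belongs to at most one face. By Proposition~\ref{prop:step}, these faces contribute at most $C_K\Gamma^C$. Lemma~\ref{lem:kruskal} gives
\[
\St(V)\le\frac{C\N}\Lambda+C\Lambda\Bigl(\frac{\N}K+C_K\|\nu_V\|+\Gamma^{-1}|\partial P|_u+C_K\Gamma^C\Bigr).
\]
Choose $\Lambda$ and then $K$ so that the total coefficient of $\N$ is at most $1/2$.
\end{proof}

\section{Contours, extension and the corona theorem}\label{sec:proofs}

\subsection{An inequality between three levels}
We keep $u$ and $\Omega_0$ as in Section~\ref{sec:step}. Let $k$ be a large integer, and let $x_0$ be large in terms of $k$. Assume that $\|f\|_\infty\le e^{-x_0}$. For a step function $b$ on $\Omega_0$ with $|b|\le e^{-x_0}$, let $\cut(b,x)$ be the infimum of $|\partial P|_u$ over the polygonal sets $P\subset\Omega_0$ with
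\[
\{|f-b|\ge e^{-x}\}\subset P\subset\{|f-b|\ge e^{-x-3}\}.
\]
For $x\ge0$ put
\[
Y(x)=\sup_b\bigl(\cut(b,x)-e^{3x}J(b)\bigr).
\]
Then $Y(x)=0$ for $x<x_0-1$, and the coarea formula gives $0\le Y(x)\le C_ue^x$.

\begin{proposition}\label{prop:three}
Let $x\ge x_0-1$, $h=x/k$ and $k\le\lambda\le k+1$. Then
\[
Y(x)\le C_kx^{10}\bigl(e^{Ax}+e^{\lambda h}Y(x-h)+e^{-\lambda h}Y(x+h)\bigr),
\]
where $A$ depends only on $\gamma_0$.
\end{proposition}

\begin{proof}
Let $\Gamma=e^{10x}$, and let $a$ be as in Proposition~\ref{prop:St}, so that $J(a)\le\Gamma^C$. Choose sets $P_-\subset P_+$ as in the definition of $\cut(a,x-h)$ and $\cut(a,x+h)$, with
\[
L_\pm=|\partial P_\pm|_u\le Y(x\pm h)+\Gamma^C .
\]
Put $\mathcal R=\Gamma^C+e^{\lambda h}L_-+e^{-\lambda h}L_+$ and $L_0=1+J(a)+L_-+L_+$. Note that $\lambda h\le2x$. We would like to use the field $|e^x(f-a)|^\lambda|u|$ on $P_+\setminus P_-$. Since $\lambda$ need not be an integer, a modification is required.

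For a value $\alpha$ of $a$, let $S$ be a component of the interior of $(P_+\setminus P_-)\cap\{a=\alpha\}$. On $S$ we have $e^{-x-h-3}\le|f-\alpha|\le e^{-x+h}$. Call a component of $\Cbar\setminus S$ a \emph{hole} if it does not meet $E$, and let $\hat S$ be the union of $S$ and its holes. For fixed $\alpha$ the sets $\hat S$ are disjoint or nested, and we keep only the maximal ones. Each hole $X$ has a simply connected neighborhood in $\Omega$. There we apply Lemma~\ref{lem:sc} to $u\mathbf 1_{X\cap\{a=\alpha\}}$ and to $f-\alpha$ at level $x+2h$. This gives a polygonal subset of $X\cap\{a=\alpha\}$ that lies between $\{|f-\alpha|\ge e^{-x-2h}\}$ and $\{|f-\alpha|\ge e^{-x-2h-1}\}$. The new edges in all holes have total $u$-length at most $Cx^5L_0$. Let $P$ be the union of these subsets and of the sets $S$. It contains every point outside $P_-$ at which $|f-a|\ge e^{-x-h}$.

Let $U$ be the harmonic function on $\hat S$ with boundary values $\log|e^x(f-\alpha)|$. Then $-h-3\le U\le h$, and $U\ge\log|e^x(f-\alpha)|$ by the maximum principle. Define $V_1=\omega|u|\mathbf 1_P$, where
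\[
\omega=|e^x(f-\alpha)|^k\,e^{(\lambda-k)U}\quad\text{on }\hat S\cap\{a=\alpha\}.
\]
On $P$ we have $\Gamma^{-1}\le|e^x(f-a)|^\lambda\le\omega\le e^{\lambda h}$. If $D\subset\Omega$ is simply connected, then the complement of $D\cap\hat S$ is connected, so $U$ has a harmonic conjugate on $D\cap\hat S$. Hence $V_1$ is a field, and $\nu_{V_1}$ consists of $\omega|\db u|$ and of $C\omega|u|\,ds$ on the edges across which the formula changes. Those edges that lie neither on $\partial P_-$ nor on the jump set of $a$ are of two kinds. On $\partial\hat S\cap\partial P_+$ we have $\omega\le e^{-\lambda h}$, and on the new edges $\omega\le e^{-2kh+h}\le e^{-\lambda h}$. Therefore
\[
\|\nu_{V_1}\|+\Gamma^{-1}|\partial P|_u\le Cx^5\mathcal R .
\]
The same bound holds for the field $V_2=|u|\mathbf 1_{P_-}$ and the set $P_-$. Proposition~\ref{prop:St} gives $\St(V_j)\le Cx^5\mathcal R$ for $j=1,2$.

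Now let $b$ be a step function, and partition $\Omega_0$ into the sets on which both $a$ and $b$ are constant. On each of them choose $x'\in\{x,x+2\}$ so that the annulus $e^{-x'-1}\le|\zeta-b|\le e^{-x'}$ is at distance at least $e^{-x}/10$ from $a$. Apply Proposition~\ref{prop:field} to $f-b$ at level $x'$ and to the restriction of $V_j$ to this set, always with an optimal connecting family for $V_j$. The weights of the restrictions add up to those of $V_j$, and their measures add up to at most $\|\nu_{V_j}\|+Ce^{2x}(J(a)+J(b))$. We obtain piecewise Lipschitz functions $\varphi_j$ with
\[
\int|\nabla\varphi_j|V_j\le Cx^{10}\bigl(\mathcal R+e^{2x}J(b)\bigr).
\]
Outside $P_-$, wherever $\nabla\varphi_1\ne0$, we have $|u|\le10^\lambda V_1$. Use a level set of $\varphi_2$ on $P_-$ and a level set of $\varphi_1$ elsewhere. This gives
\[
\cut(b,x)\le J(a)+J(b)+L_-+C_kx^{10}\bigl(\mathcal R+e^{2x}J(b)\bigr).
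\]
The coefficient of $J(b)$ is at most $e^{3x}$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contour}]
Fix $k\ge A+2$, and let $\Psi(x)=\exp(kx+2\sqrt x)$. The number $\Theta=\sup Y/\Psi$ is finite. Apply Proposition~\ref{prop:three} with $\lambda=k+x^{-1/2}$. By the strict concavity of the square root,
\[
e^{\mp\lambda h}\Psi(x\pm h)\le e^{-c_k\sqrt x}\,\Psi(x).
\]
If $x_0$ is large, it follows that $Y/\Psi\le1+\Theta/2$ everywhere. Hence $\Theta\le2$. Neither $k$ nor $x_0$ depends on $u$ or $f$. For general $f$, apply this to $e^{-x_0}f$, with $b=0$ and $x=x_0+\log(1/\delta)$. Outside $\Omega_0$ let $P$ coincide with $\{|f|\ge\delta\}$.
\end{proof}

\subsection{Duality}
\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $G$ be a smooth function on $\Omega$ that equals $h/f$ on $\{\delta/60<|f|<3\delta/4\}$. Consider the pairs $(b,\varphi)\in L^\infty(\Omega)^2$ such that $\|b\|_\infty\le T$, $0\le\varphi\le1$, $\varphi=1$ on $\{|f|\ge\delta/2\}$ and $\varphi=0$ on $\{|f|<\delta/50\}$. They form a weak-star compact convex set. Suppose that none of them satisfies $\db b=G\,\db\varphi$ in the sense of distributions. By the Hahn--Banach theorem there is then $u\in C_c^\infty(\Omega)$ with
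\[
|\langle G\,\db\varphi,u\rangle|>T\int|\db u|
\]
for all these $\varphi$. For $T=C\delta^{-N-1}$ this contradicts Theorem~\ref{thm:contour}, applied with $\delta/2$ and $\varphi=\mathbf 1_P$. So a solution $(b,\varphi)$ exists. The function $H=(1-\varphi)h+fb$ is analytic in $\Omega$, and $H-h=f(b-\varphi h/f)$ on $U$. It remains to increase $N$ by one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corona}]
Let $U_0=\Omega$ and $U_j=\{z\in\Omega:|f_1|,\dots,|f_j|<\delta\}$. The components of all $U_j$ satisfy \eqref{eq:H} with one constant. Indeed, let $w\in U_j$, and let $\zeta$ be a nearest point outside $U_j$. If $|w-\zeta|\ge d(w)/2$, use \eqref{eq:H}. Otherwise $\zeta\in\Omega$ and $|f_i(\zeta)|\ge\delta$ for some $i\le j$. By the maximum principle, the component of $\{|f_i|\ge\delta\}$ through $\zeta$ is not compact in $\Omega$, and \eqref{eq:continuum} applies.

On $U_{n-1}$ the function $1/f_n$ is bounded by $1/\delta$. Suppose that $\sum_{i>j}f_ih_i=1$ on $U_j$, with bounded analytic $h_i$. Apply Theorem~\ref{thm:ext} to $f_j$ in each component of $U_{j-1}$. We obtain functions $H_i$, $i>j$, and we put
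\[
H_j=\Bigl(1-\sum_{i>j}f_iH_i\Bigr)\Big/f_j .
\]
On a component where $f_j\equiv0$ we take $H_i=h_i$ and $H_j=0$. Then $H_j$ is bounded and analytic, $\sum_{i\ge j}f_iH_i=1$ on $U_{j-1}$, and the sum of the norms has grown by a factor at most $C\delta^{-N-1}$. Induction down to $j=1$ completes the proof.
\end{proof}

\section{$\BMOA$ and the density of analytic capacity}\label{sec:ex}

We use Murai's estimate, in the form given in \cite[Chapter~4]{To}. If $X$ is a compact subset of a rectifiable curve of length $l$, then
\begin{equation}\label{eq:murai}
\gamma(X)\ge c\,\mathcal H^1_\infty(X)^{3/2}\,l^{-1/2},
\end{equation}
where $\mathcal H^s_\infty$ denotes Hausdorff content.

\begin{proposition}\label{prop:bmoa}
If a universal covering $F\colon\D\to\Omega\subset\C$ satisfies $\log F'\in\BMOA(\D)$, then $\Omega$ is analytically homogeneous.
\end{proposition}

\begin{proof}
Here the constants depend on the $\BMOA$ seminorm of $\log F'$. This seminorm stays bounded when $F$ is composed with automorphisms of $\D$, and $d(F(z))\asymp(1-|z|)|F'(z)|$ because $\log F'$ is a Bloch function (see \cite[Sections~3 and~6]{MT}). So we may assume that $F(0)=w$ and $F'(0)=1$, and we must show that $c_\Omega(w)\ge c$.

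Fix a small $\eps$, and let $z_I$ be the center of the Whitney box of a dyadic arc $I$. The usual stopping time argument for $\BMOA$ (compare \cite{BJ}) divides the dyadic arcs into trees whose tops have total length at most $C$. Each tree is a single arc, or else $|\log F'-\log F'(z_I)|\le\eps$ on all of its Whitney boxes, where $I$ is its top. In the second case $F/F'(z_I)$ is bi-Lipschitz on the set formed by the centers of these boxes and the points of $I$ that never leave the tree.

For a large constant $j_0$ there is a compact set $X\subset\partial\D$ with $|X|\ge\pi$ whose points belong to at most $j_0$ tops. On the radii ending in $X$ we have $|\log F'|\le C$. Hence $F$ extends to a Lipschitz map of $X$ into $E$, with $|F-w|\asymp1$.

We claim that if $I$ is a top with $|X\cap I|\ge\beta|I|$, then $F(X\cap I)$ carries a measure $\sigma$ of mass $c_\beta|I|$ with $\sigma(D(z,r))\le r$ for all discs. We argue by downward induction on the number of tops that contain $I$. If the tree is a single arc, use one of the halves of $I$. If half of $X\cap I$ never leaves the tree, use the image of arclength. Otherwise the next tops $I'\subset I$ with $|X\cap I'|\ge\beta|I'|/4$ have total length at least $\beta|I|/4$. Choose a subfamily of comparable total length whose dilates by a large constant are disjoint. Since $F(X\cap I')\subset D(F(z_{I'}),C|I'|)$, the distances between these images are comparable to the distances between the arcs. A constant multiple of the sum of their measures is therefore as required.

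Thus $\mathcal H^1_\infty(F(X))\ge c$. The image of $X$ under the Lipschitz map $1/(F-w)$ also has content at least $c$, and it lies on a curve of length at most $C$. Now \eqref{eq:murai} gives $c_\Omega(w)\ge c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
Part (a) follows from Proposition~\ref{prop:bmoa} and Theorem~\ref{thm:corona}.

For (b), let $w\in\C\setminus K$, let $x\in K$ be a nearest point, and put $d=|w-x|$ and $\rho=\min\{d,\diam K\}$. For a small constant $\eps$, the Ahlfors function $h$ of $K\cap\overline D(x,\eps\rho)$ satisfies
\[
|h'(w)|\ge c\eps\rho/d^2-C(\eps\rho)^2/d^3\ge c'\rho/d^2 .
\]
Fix $x_1\in K$ and let $\phi(z)=1/(z-x_1)$. Then
\[
\frac{\dist(\phi(w),\phi(K))}{|\phi'(w)|}=\min_{\zeta\in K}\frac{|w-\zeta||w-x_1|}{|\zeta-x_1|}\ge\frac{d^2}{2\rho}.
\]
Hence the image under $\phi$ of each component of $\Cbar\setminus K$ satisfies \eqref{eq:H}.

For (c), let $s=\log4/\log(1/\lambda)>1$. The natural measure on the Cantor set $K$ shows that $\mathcal H^s_\infty(K\cap\overline D(x,r))\ge cr^s$ for $x\in K$ and $r\le\diam K$. Since $\gamma\ge c_s(\mathcal H^s_\infty)^{1/s}$ for $s>1$ \cite[Chapter~1]{To}, condition \eqref{eq:density} holds and (b) applies.
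\end{proof}

\end{document}
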